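\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sing}{\mathfrak S}
\newcommand{\vre}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}

\title[Values of definite quaternary forms]{Gaps between values of
positive definite quadratic forms in four variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Q$ be a positive definite quadratic form in four variables which is
not proportional to an integral form. We prove that the gaps between
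consecutive values of $Q$ on $\Z^4$ tend to zero. In five or more
variables this is the Davenport--Lewis conjecture, proved by G\"otze. We
show that the number of $x\in\Z^4$ with $T<Q[x]<T+\vre$ has order $T$, up
to a factor $\log\log T$. Under a doubly exponential Diophantine
condition it is asymptotic to the volume of the shell, and some such
condition is necessary. The proof uses duality between a lattice orbit on
the Lagrangian Grassmannian and an orbit of $\SL(2,\R)$ on the space of
symplectic lattices.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $Q$ be a positive definite real symmetric $d\times d$ matrix, and
write $Q[x]={}^txQx$. We call $Q$ \emph{irrational} if it is not a scalar
multiple of an integer matrix. Let $0=v_0<v_1<\cdots$ be the distinct
values of $Q$ on $\Z^d$. The question addressed here is whether
$v_{n+1}-v_n\to0$ for irrational $Q$. In quantitative form, one fixes a
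bounded interval $J$ and asks for the size of
$$N(T,J)=\#\{x\in\Z^d: Q[x]-T\in J\}$$
for every large $T$.

\subsection{A simple case}
Consider $x_1^2+x_2^2+x_3^2+\alpha x_4^2$. For $\alpha=1$, Jacobi's
formula shows that an odd integer $m$ has $8\sum_{n\mid m}n$
representations. For $\alpha=\sqrt2$ our results give
$$N(T,J)\sim 2^{-1/4}\pi^2|J|\,T.$$
The difficulty is already present in this example. The theta series which
counts the solutions has typical size $T$. So the minor arcs in the circle
method, estimated in absolute value, are as large as the main term. For
rational $\alpha$, Kloosterman \cite{Kl} obtained the missing cancellation
from complete exponential sums. For irrational $\alpha$ we obtain it from
homogeneous dynamics.

\subsection{The general problem}
Davenport and Lewis \cite{DL} conjectured that the gaps tend to zero for
all irrational $Q$ when $d\ge5$. Bentkus and G\"otze \cite{BG} proved this
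for $d\ge9$, and G\"otze \cite{Goe} for $d\ge5$. Buterus, G\"otze, Hille
and Margulis \cite{BGHM} gave effective estimates in all signatures, again
for $d\ge5$. For $d=2$ the statement is false, since there are only $O(T)$
values below $T$. To our knowledge the cases $d=3,4$ have remained open;
see \cite{Go}. We settle the case $d=4$. The method does not reach $d=3$,
and it gives no rate of decay for the gaps.

The approach resembles the work of Gorodnik and Weiss \cite{GW}. To study
a sum over an orbit of a lattice $\Gamma\subset G$ on a homogeneous
variety, they thicken each term into a piece of an orbit of a connected
group on $G/\Gamma$, and then apply a theorem of Shah \cite{Sh}. In their
application to indefinite forms, the connected group is the orthogonal
group. For a definite form that group is compact and yields nothing. We
take instead $G=\Sp(8,\R)$, and the subgroup $H\cong\SL(2,\R)$ which
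commutes with the orthogonal group.

The theta series of $Q$ is the restriction of an automorphic function to
an $H$-orbit. Its peaks are indexed by the rational Lagrangian subspaces,
which form a dense lattice orbit in the Lagrangian Grassmannian. Duality
bounds the sum over the peaks by integrals along the $H$-orbit, of a
function which is more integrable than the theta series. Once the peaks
are removed, Shah's theorem supplies the cancellation. Our test functions
are unbounded and the $H$-orbit need not be dense, so the statements of
\cite{GW} do not apply.

Several ingredients have earlier sources. The lattices which control the
theta series are those of \cite{Goe,BGHM}. Marklof \cite{Mar} combined
theta series with the theorems of Ratner and Shah, and the treatment of
twisted horocycle integrals follows Venkatesh \cite{Ve}. The moment bound
in \S\ref{s:basics} uses the method of Eskin, Margulis and Mozes
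\cite{EMM1}, with exponents chosen in the manner of \cite{BQ}. The central
boxes of \S\ref{s:duality} play the role of the quasinull subspaces of
\cite{EMM2}, and we count them by linearization in the sense of \cite{DM}.
When $Q$ is extremely close to a rational form we use Kloosterman's
method, with a linear phase as in \cite{Mag}.

The main theorem is stated in \S\ref{s:results}. We first record two
consequences.

\subsection{Applications}
\subsubsection{Gaps between values}

\begin{cor}\label{c:gaps}
Let $Q$ be an irrational positive definite form in $d\ge4$ variables. Then
$v_{n+1}-v_n\to0$.
\end{cor}

Equivalently, on a flat torus of dimension at least four, either all
Laplace eigenvalues are integer multiples of one number, or the gaps in
the spectrum tend to zero.

\subsubsection{Integer points in thin shells}

\begin{cor}\label{c:shell}
Let $d=4$, and suppose that some ratio $Q_{ij}/Q_{11}$ is irrational and
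not a Liouville number. Then for every $\vre>0$,
$$\#\{x\in\Z^4:T<Q[x]<T+\vre\}\sim\frac{\pi^2\vre}{\sqrt{\det Q}}\,T.$$
In particular this holds for almost every $Q$, and for every irrational
$Q$ with algebraic entries.
\end{cor}

\section{Notation and Statement of Results}\label{s:results}

\subsection{The general setup}
From now on $d=4$, the form $Q$ is fixed, and $c_Q=\pi^2/\sqrt{\det Q}$.
Matrices carry the operator norm, and $e(z)=e^{2\pi iz}$. Unless stated
otherwise, implied constants may depend on $Q$ and on fixed intervals and
test functions. Put
$$\Delta(h)=\min\{\|Q-sA\|: s\in\R,\ A \text{ integral and symmetric},\
\|A\|\le h\}.$$
We consider two hypotheses, of which the second implies the first.

\begin{itemize}
\item[{\bf IR}] {\bf Irrationality.} $\Delta(h)>0$ for all $h$.
\item[{\bf DC}] {\bf Diophantine condition.}
$\Delta(h)\ge\exp(-\exp(h^{1/5}))$ for all large $h$.
\end{itemize}

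\begin{thm}\label{t:main}
Let $J$ be a bounded interval of positive length. If IR holds, then for
all large $T$,
\begin{equation}\label{e:bounds}
\frac{T}{\log\log T}\ll N(T,J)\ll T\log\log T .
\end{equation}
If DC holds, then
\begin{equation}\label{e:asymp}
N(T,J)\sim c_Q|J|\,T .
\end{equation}
\end{thm}

Hypothesis IR alone does not imply \eqref{e:asymp}; see
\S\ref{s:examples}.

\subsection{Resonance}
Call $T$ \emph{resonant} if $\Delta(T^{0.01})\le T^{-0.99}$. Theorem
\ref{t:main} is the union of the next two statements.

\begin{thm}\label{t:nonres}
If IR holds, then \eqref{e:asymp} holds as $T\to\infty$ through
non-resonant values.
\end{thm}

\begin{thm}\label{t:res}
Both assertions of Theorem \ref{t:main} hold as $T\to\infty$ through
resonant values.
\end{thm}

\subsection{The theta series}
For $\tau=t+iy$ with $y>0$, and for $M>0$, let
$$F(\tau)=y\sum_{x\in\Z^4}e^{\pi i\tau Q[x]},\qquad
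F_M=F\cdot\min(1,M/|F|).$$
Theorem \ref{t:nonres} rests on one result about the bounded part of $F$
and one about its peaks.

\begin{prop}\label{p:twist}
For every $M>0$ and $\psi\in C_c(\R)$,
$$\int\psi(t)F_M(t+iy)\,e^{-\pi it/y}\,dt\longrightarrow0
\quad\text{as }y\to0 .$$
\end{prop}

\begin{thm}\label{t:cusp}
Suppose IR holds and let $I$ be a bounded interval. Then
$$\lim_{M\to\infty}\ \limsup_{T\to\infty}
\int_{\{t\in I:\ |t|>M/T,\ |F(t+i/T)|>M\}}|F(t+i/T)|\,dt=0,$$
where $T$ runs through non-resonant values.
\end{thm}

\section{Basics}\label{s:basics}

\subsection{Symplectic lattices}
Let $G=\Sp(8,\R)$ be the group preserving the form $m\cdot n'-n\cdot m'$
on $\R^4\oplus\R^4=\R^2\otimes\R^4$, and let $H=\SL(2,\R)\otimes1$. With
$R=Q^{1/2}$, put
$$a_y=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\quad
u_t=\begin{pmatrix}1&0\\t&1\end{pmatrix},\quad
g_Q=\begin{pmatrix}R&0\\0&R^{-1}\end{pmatrix},$$
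and let $g_\tau=a_yu_tg_Q$ and $\Lambda_\tau=g_\tau\Z^8$. Then
\begin{equation}\label{e:step}
a_bu_s\,g_{t+iy}=g_{t+sy+iby}.
\end{equation}

For $\Lambda\in G\Z^8$, let $\lambda_1\le\dots\le\lambda_8$ be its
successive minima. Set $\alpha_0=1$ and
$\alpha_j=(\lambda_1\cdots\lambda_j)^{-1}$. For $\Lambda=\Lambda_\tau$ we
write $\lambda_j(\tau)$ and $\alpha_j(\tau)$. The dual lattice of
$\Lambda$ is isometric to $\Lambda$, so Mahler's transference theorem
\cite[Ch.~VIII]{Ca} gives
\begin{equation}\label{e:mahler}
\lambda_j\lambda_{9-j}\asymp1 .
\end{equation}
In particular $\lambda_4\ll1\ll\lambda_5$ and $\alpha_5\asymp\alpha_3$.

\begin{lemma}\label{l:theta}
$|F(\tau)|\ll\alpha_4(\tau)^{1/2}$.
\end{lemma}

\begin{proof}
Expand $|F|^2$ as a sum over pairs $z\pm m/2$, where $m\in\Z^4$ and
$z\in\Z^4+m/2$. Poisson summation in $z$ gives
$$|F(\tau)|^2=\frac1{4\sqrt{\det Q}}\sum_{m,n\in\Z^4}(-1)^{m\cdot n}
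e^{-\pi\|g_\tau(m,n)\|^2/2}.$$
This is $\ll\prod_{j=1}^8(1+\lambda_j^{-1})\ll\alpha_4$.
\end{proof}

\begin{lemma}\label{l:gap}
Let $1\le j\le4$ and $W\ge1$. Suppose $\lambda_j(\Lambda)<1$ and
$\lambda_{j+1}(\Lambda)>W^2\lambda_j(\Lambda)$. Let $V$ be the span of the
vectors of $\Lambda$ of length at most $\lambda_j(\Lambda)$, and let $w$
be the exterior product of a basis of $V\cap\Lambda$. Then $V$ is
isotropic of dimension $j$. If $g\in G$ and $\|g^{\pm1}\|\le W$, then the
vectors of $g\Lambda$ of length at most $\lambda_j(g\Lambda)$ span $gV$,
and $\alpha_j(g\Lambda)\asymp\|gw\|^{-1}$ with absolute constants.
\end{lemma}

\begin{proof}
The symplectic form is integral on $\Lambda$, so it vanishes on pairs of
vectors shorter than $1$. The space $gV$ contains $j$ independent vectors
of $g\Lambda$ of length at most $W\lambda_j$. Vectors of $g\Lambda$
outside $gV$ have length at least $\lambda_{j+1}/W>W\lambda_j$. Now apply
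Minkowski's second theorem to $g(V\cap\Lambda)$.
\end{proof}

\subsection{A moment bound}
Let $v$ be a vector in an irreducible representation of $H$ of dimension
$k+1$. In a weight basis, let $p_v(t)$ be the coordinate of $u_tv$ along
the line fixed by all $u_s$. It is a polynomial of degree at most $k$ and
norm $\asymp\|v\|$. The other coordinates are constant multiples of its
derivatives. Hence
\begin{equation}\label{e:rep}
\|a_yu_tv\|\asymp y^{-k/2}\max_{0\le l\le k}y^l|p_v^{(l)}(t)|
\asymp y^{-k/2}\max_{|t'-t|\le y}|p_v(t')| .
\end{equation}

\begin{lemma}\label{l:contract}
Let $1\le j\le4$ and $0<\beta<2/j$. Then
$$\|w\|^{\beta}\int_{-1}^1\|a_bu_sw\|^{-\beta}\,ds\longrightarrow0
\quad\text{as }b\to0,$$
uniformly over nonzero decomposable $w\in\bigwedge^j\R^8$ which represent
isotropic subspaces.
\end{lemma}

\begin{proof}
Take $\|w\|=1$. A nonzero $H$-invariant subspace is preserved by
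$(m,n)\mapsto(-n,m)$, so it is not isotropic. Thus $w$ is not fixed by
$H$. Fix a decomposition of $\bigwedge^j\R^8$ into irreducible summands.
By compactness, $w$ has a component $v$ with $\|v\|\gg1$ in a summand of
dimension $k+1$, where $1\le k\le j$.

Let $Z$ be the set of real parts of the roots of $p_v$. Some point of
$[s-b,s+b]$ is at distance $\gg b$ from $Z$. Factoring $p_v$ and
evaluating there, we get from \eqref{e:rep} that for $|s|\le1$ and
$b\le1$,
$$\|a_bu_sw\|\gg b^{-k/2}\min\big(1,\,b+\operatorname{dist}(s,Z)\big)^k .$$
So the integral is $\ll b^{k\beta/2}\int_0^1(b+s)^{-k\beta}ds$. This tends
to zero because $0<k\beta<2$.
\end{proof}

\begin{prop}\label{p:moment}
For every bounded interval $I$,
$$\sup_{0<y\le1}\int_I\big(\alpha_1(t+iy)^{10/7}
+\alpha_3(t+iy)^{5/9}\big)\,dt<\infty .$$
\end{prop}

\begin{proof}
Let $(p_0,\dots,p_5)=(0,\,0.7,\,1.3,\,1.8,\,2.2,\,1.8)$. For $1\le j\le4$
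we have $p_j>j/2$ and $2p_j-p_{j-1}-p_{j+1}\ge0.1$. Put
$\Phi=\max_{1\le j\le4}\alpha_j^{1/p_j}$. We show that there are
$b\in(0,1)$ and $C$ such that, for all $\Lambda\in G\Z^8$,
\begin{equation}\label{e:drift}
\frac12\int_{-1}^1\Phi(a_bu_s\Lambda)\,ds\le\frac12\Phi(\Lambda)+C .
\end{equation}

Given $b$, choose $W$ with $\|(a_bu_s)^{\pm1}\|\le W$ for $|s|\le1$. These
elements change each $\alpha_j^{1/p_j}$ by a factor of at most $W^2$.
Suppose the index $j$ attains the maximum in $\Phi(a_bu_s\Lambda)$ for
some $|s|\le1$. Then $\alpha_j(\Lambda)^{1/p_j}\ge W^{-4}\Phi(\Lambda)$.
So for $\Phi(\Lambda)\ge1$, the lattice $\Lambda$ satisfies
$$\frac{\lambda_{j+1}}{\lambda_j}
=\frac{\alpha_j^2}{\alpha_{j-1}\alpha_{j+1}}
\gg W^{-18}\,\Phi(\Lambda)^{0.1}.$$
Also $\lambda_j\lambda_{j+1}\ll1$ by \eqref{e:mahler}. Thus, if
$\Phi(\Lambda)$ exceeds a threshold depending on $b$, Lemma \ref{l:gap}
applies to each such $j$ and provides a vector $w_j$. Summing over these
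$j$, we have with absolute constants
$$\Phi(a_bu_s\Lambda)\ll\sum_j\|a_bu_sw_j\|^{-1/p_j},\qquad
\|w_j\|^{-1/p_j}\ll\Phi(\Lambda).$$
For small $b$, Lemma \ref{l:contract} now gives \eqref{e:drift} above the
threshold. Below the threshold the left side is bounded.

Let $E(y,r)=\int_{-r}^r\Phi(\Lambda_{t+iy})\,dt$. By \eqref{e:step} and
\eqref{e:drift},
$$E(by,r)\le\tfrac12E(y,r+y)+2C(r+y).$$
Iterate until the height lies in $(b,1]$. The radius grows by at most
$(1-b)^{-1}$ in total, so $E(y,r)$ is bounded for $0<y\le1$.
\end{proof}

\section{Duality}\label{s:duality}

In this section we attach a point of a lattice orbit to each peak of $F$.
We then bound the sum over these points by an integral along the
$H$-orbit.

\subsection{The lattice orbit}
Let $\mathcal L$ be the set of rational Lagrangian subspaces of $\R^8$. It
is one orbit of $\Sp(8,\Z)$. For $L\in\mathcal L$, let $d_L(\tau)$ be the
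covolume of $g_\tau(L\cap\Z^8)$ in $g_\tau L$. Let the columns of
$\binom{X}{X'}$ be a basis of $L\cap\Z^8$. Identify $(v,v')\in\R^8$ with
$v'+iv\in\C^4$. On a Lagrangian subspace the Hermitian product is real, so
\begin{equation}\label{e:dL}
d_L(\tau)=y^{-2}|P_L(\tau)|,\qquad P_L(\tau)=\det(\tau RX+R^{-1}X').
\end{equation}
The real polynomial $P_L$ has no zeros with $y>0$, so its roots are real.
We list them as $z_1,\dots,z_4$, with $z_j=\infty$ for missing roots.

If $\deg P_L=4$, then $g_QL=\{(v,-E_Lv):v\in\R^4\}$ for a symmetric matrix
$E_L$ with eigenvalues $z_1,\dots,z_4$. In this case
\begin{equation}\label{e:graph}
g_\tau L\text{ is the graph of }(t-E_L)/y .
\end{equation}

\begin{lemma}\label{l:one}
Let $0<y\le\rho\le Y$, and let $B$ be an interval of length $Y$. With an
absolute constant,
\begin{equation}\label{e:one}
\int_Bd_L(t+iy)^{-1/2}\,dt\ll\int_Bd_L(t+iY)^{-1/2}\,dt .
\end{equation}
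If no point of $B$ is within $\rho$ of all of $z_1,\dots,z_4$, the right
side may be multiplied by $(y/\rho)^{1/4}$.
\end{lemma}

\begin{proof}
For $t,t'\in B$, \eqref{e:dL} gives
$$\frac{d_L(t+iy)^{-1/2}}{d_L(t'+iY)^{-1/2}}
\ll\prod_{j=1}^4r_j(t)^{1/4},\qquad
r_j(t)=\frac{yY}{y^2+(t-z_j)^2}+\frac yY .$$
Since $\int_Br_j\ll Y$, H\"older's inequality in $t$ and an average over
$t'$ give \eqref{e:one}. Under the extra assumption, the four sets
$\{t\in B:|t-z_j|>\rho\}$ cover $B$. The integral of $r_j$ over the $j$-th
set is $\ll Yy/\rho$, and we apply H\"older's inequality on each set.
\end{proof}

\subsection{Thickening}
Fix $I=[-r,r]$ and let $I'=[-r-1,r+1]$. Using \eqref{e:mahler}, fix
$c_0\in(0,1/3)$ so small that
\begin{itemize}
\item[(a)] $\lambda_4(t+iY)\ge c_0$ for $t\in I$ and $1/2\le Y\le1$;
\item[(b)] $\lambda_4<3c_0$ implies $\lambda_5>9\lambda_4$, for every
lattice in $G\Z^8$.
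\end{itemize}
When $\lambda_4(\tau)<3c_0$, Lemma \ref{l:gap} applies with $j=4$ and
$W=3$. Write the resulting subspace as $g_\tau L(\tau)$, with
$L(\tau)\in\mathcal L$. Then $\alpha_4(\tau)\asymp d_{L(\tau)}(\tau)^{-1}$.

Let $y=1/T$, and for integers $0\le k\le\log_2T$ put
$$y_k=2^ky,\qquad \ell_k=2^{k/10^4}.$$
For $t\in I$, let $k(t)$ be the least $k\ge0$ with
$\lambda_4(t+iy_k)\ge c_0$. It exists by (a). For $k\ge1$, a \emph{box of
level $k$} is an interval $B=[ny_k,(n+1)y_k)$, $n\in\Z$, which contains
some $t\in I$ with $k(t)=k$. All boxes lie in $I'$.

Let $B$ and $t$ be as above, and let $t'\in B$. Consider the chain
$$t+iy_0,\quad t+iy_1,\quad\dots,\quad t+iy_{k-1},\quad t'+iy_k .$$
By \eqref{e:step}, consecutive lattices differ by an element $g$ with
$\|g^{\pm1}\|<3$. By Lemma \ref{l:gap}, $L(\cdot)$ is defined and constant
along the chain. Its value $L_B$ therefore depends only on $B$. Since
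$\lambda_4(t+iy_k)\ge c_0$, we also have
$c_0/2\le\lambda_4(t'+iy_k)<3c_0$. With Lemma \ref{l:theta} this gives
\begin{align}
|F(t+iy)|&\ll d_{L_B}(t+iy)^{-1/2}
&&(t\in B\cap I,\ k(t)=k),\label{e:peak}\\
d_{L_B}(t'+iy_k)&\asymp\alpha_3(t'+iy_k)^{-1}\ll1
&&(t'\in B).\label{e:birth}
\end{align}

Call $B$ \emph{central} if $\deg P_{L_B}=4$ and there is $t_B\in B$ with
$$\|E_{L_B}-t_B\|\le\ell_ky .$$

\begin{prop}\label{p:duality}
Let $\mathcal B$ be a set of boxes of level $k$, with union $U$. Then
$$\sum_{B\in\mathcal B}\int_Bd_{L_B}(t+iy)^{-1/2}\,dt
\ll\int_U\alpha_3(t+iy_k)^{1/2}\,dt\ll|U|^{1/10}.$$
If no box in $\mathcal B$ is central, the sum is $\ll\ell_k^{-1/4}$.
\end{prop}

\begin{proof}
Apply Lemma \ref{l:one} with $Y=y_k$ and $\rho=\ell_ky$, and use
\eqref{e:birth}. Boxes of one level are disjoint. The bound by
$|U|^{1/10}$ follows from H\"older's inequality and Proposition
\ref{p:moment}.
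\end{proof}

There are about $\log_2T$ levels, and we need a bound which can be summed
over them. For non-central boxes we now have one. It remains to show that
central boxes are rare.

\section{Ratner theory and linearization}\label{s:ratner}

\subsection{Central boxes}

\begin{prop}\label{p:sparse}
There is $K_0$ such that, for all large non-resonant $T$ and all
$k\ge K_0$, the union of the central boxes of level $k$ has measure
$\ll\ell_k^{-1}+y_k$.
\end{prop}

The idea is that three nearby central boxes produce a rational tensor
decomposition of $\R^8$ which is close to $\R^2\otimes\R^4$. We encode
such decompositions as follows.

Let $L_1,L_2,L_3\subset\R^8$ be pairwise complementary subspaces of
dimension four. Let $p_{ij}$ be the projection onto $L_i$ along $L_j$.
The maps $p_{13}|_{L_2}$ and $p_{23}|_{L_1}$ are mutually inverse. Hence
$$e_{11}=p_{12},\quad e_{22}=p_{21},\quad e_{12}=p_{13}p_{21},\quad
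e_{21}=p_{23}p_{12}$$
form a system of $2\times2$ matrix units. Put
$$\sigma(L_1,L_2,L_3)=\sum_{i,j=1}^2e_{ij}\otimes e_{ji}
\in\End(\R^8)\otimes\End(\R^8).$$
This construction is equivariant under $\GL(8,\R)$, which acts on the
target by conjugation. If each $L_i$ is the tensor product of a line in
$\R^2$ with $\R^4$, the result is always the same tensor $\sigma_0$. It is
the operator on $(\R^2\otimes\R^4)^{\otimes2}$ which exchanges the two
factors $\R^2$, and it is fixed by $H$ and by $1\otimes\GL(4,\R)$. The
group $\GL(8,\R)$ is transitive on triples, so all the tensors
$\sigma(L_1,L_2,L_3)$ lie in the orbit
$\mathcal V=\GL(8,\R)\cdot\sigma_0$.

\begin{proof}[Proof of Proposition \ref{p:sparse}]
Write $\ell=\ell_k$ and $Y=y_k$. By choosing $K_0$ large we may assume
that $\ell$ is large. Put
$$\vre_0=\ell^{10}2^{-k},\qquad\vre_1=\ell^{14}2^{-k}\le\ell^{-100}.$$
Let $\mathcal V_\ell$ be the set of $\sigma\in\mathcal V$ such that
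$q\sigma$ has integer entries for some integer $1\le q\le\ell^{33}$. For
such $\sigma$ let
$$\delta_\sigma(t)=\|g_{t+iY}\cdot\sigma-\sigma_0\| .$$

First discard the central boxes containing a point $t$ with
$\lambda_1(t+iY)<1/\ell$. On such a box $\alpha_1(t+iY)>\ell/2$
everywhere, so by Proposition \ref{p:moment} their total measure is
$\ll1/\ell$. List the remaining central boxes from left to right as
$B_1,B_2,\dots$. Call $B_n$ \emph{crowded} if $B_{n+4}$ exists and is at
distance at most $\ell Y$ from $B_n$. Considering each residue class of
$n$ modulo $4$, we see that $O(1+(\ell Y)^{-1})$ boxes are not crowded.
Their measure is $\ll Y+1/\ell$. It remains to prove that the union
$\mathcal C$ of the crowded boxes has measure $\ll1/\ell$.

\begin{claim}\label{cl:exist}
For each $t\in\mathcal C$ there is $\sigma\in\mathcal V_\ell$ with
$\delta_\sigma(t)\le\vre_0$. Every other $\sigma'\in\mathcal V_\ell$ has
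$\delta_{\sigma'}(t)>\vre_1$.
\end{claim}

Let $t\in B_n$ and $\tau=t+iY$. Let $L_1,L_2,L_3$ and $t_1,t_2,t_3$ be the
subspaces $L_B$ and the points $t_B$ for $B=B_n,B_{n+2},B_{n+4}$. The
numbers $s_i=(t-t_i)/Y$ satisfy $|s_i|\le3\ell$, and $|s_i-s_j|\ge1$ for
$i\ne j$. By \eqref{e:graph}, $g_\tau L_i$ is the graph of a matrix $M_i$
with $\|M_i-s_i\|\le\ell2^{-k}$. In particular the $L_i$ are pairwise
complementary. Let $\sigma=\sigma(L_1,L_2,L_3)$.

The projection onto the graph of $M_i$ along the graph of $M_j$ is
$$(v,v')\mapsto(w,M_iw),\qquad w=(M_i-M_j)^{-1}(v'-M_jv).$$
It has norm $\ll\ell^2$. It changes by $O(\ell^32^{-k})$ if $M_i,M_j$ are
replaced by $s_i,s_j$. Each term of $\sigma$ involves at most four
projections, so $\delta_\sigma(t)\ll\ell^92^{-k}$.

Let $n_{ij}$ be the index of $(L_i\cap\Z^8)+(L_j\cap\Z^8)$ in $\Z^8$. Then
$n_{ij}p_{ij}$ is integral. By \eqref{e:step} and \eqref{e:birth},
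$d_{L_i}(\tau)\ll\ell^4$. So
$n_{ij}\le d_{L_i}(\tau)d_{L_j}(\tau)\ll\ell^8$. Thus $q\sigma$ is
integral for $q=n_{12}^2n_{13}n_{23}\ll\ell^{32}$. This proves the first
assertion.

Since $\lambda_1(\tau)\ge1/\ell$, by \eqref{e:mahler} both $\Lambda_\tau$
and its dual contain eight independent vectors of length $\ll\ell$. Let
$\sigma'\ne\sigma$ in $\mathcal V_\ell$. Then
$g_\tau\cdot(\sigma-\sigma')$ has a nonzero pairing with a tensor product
of four of these vectors. The pairing is rational with denominator at most
$\ell^{66}$. Hence $\|g_\tau\cdot(\sigma-\sigma')\|\gg\ell^{-70}$, which
gives the second assertion.

\begin{claim}\label{cl:leave}
No $\sigma\in\mathcal V_\ell$ satisfies $\delta_\sigma\le\vre_1$ on all of
$I'$.
\end{claim}

Suppose $\sigma$ does. Write $g_Q\cdot\sigma-\sigma_0=v^0+v'$, where $v^0$
is fixed by $H$ and $v'$ lies in the sum of the nontrivial irreducible
subrepresentations. These have dimension $3$ or $5$. Since
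$\delta_\sigma(t)=\|v^0+a_Yu_tv'\|$, we get from \eqref{e:rep}
$$\|v^0\|\ll\vre_1,\qquad\|v'\|\ll\vre_1Y=\ell^{14}/T .$$

As an orbit of a real algebraic group, $\mathcal V$ is an embedded
submanifold. Its tangent space at $\sigma_0$ is an $H$-equivariant image
of
$$\mathfrak{gl}_8/(1\otimes\mathfrak{gl}_4)
\cong\mathfrak{sl}_2\otimes\mathfrak{gl}_4,$$
so it lies in the sum of the nontrivial subrepresentations. Therefore
$\|v^0\|\ll\|v^0+v'\|^2$. As $\vre_1$ is small, this forces
$\|v^0\|\le\|v'\|$. We conclude that
$$\|\sigma-g_Q^{-1}\cdot\sigma_0\|\ll\ell^{14}/T .$$

Conjugation by $g_Q^{-1}$ turns the identity blocks of the two standard
off-diagonal matrix units into $Q$ and $Q^{-1}$. So the numbers
$Q_{ij}(Q^{-1})_{11}$ are among the entries of $g_Q^{-1}\cdot\sigma_0$.
Arrange the corresponding entries of $q\sigma$ into a matrix and add its
transpose. This gives an integral symmetric matrix $A$ with
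$\|A\|\ll\ell^{33}$ and $\|Q-sA\|\ll\ell^{14}/T$ for some $s$. Since
$\ell\le T^{0.0001}$ and $T$ is large, $T$ is resonant. This contradiction
proves the claim.

\medskip

For $t\in\mathcal C$, take $\sigma$ from Claim \ref{cl:exist}. Let $I_t$
be the component of $\{t'\in I':\delta_\sigma(t')\le\vre_1\}$ containing
$t$. By Claim \ref{cl:leave}, $\max_{I_t}\delta_\sigma=\vre_1$. By Claim
\ref{cl:exist}, applied at each point of $\mathcal C\cap I_t$, we have
$\delta_\sigma\le\vre_0$ on that set. Now $\delta_\sigma$ is the norm of a
polynomial map of degree at most $4$, so Remez's inequality gives
$$|\mathcal C\cap I_t|\ll(\vre_0/\vre_1)^{1/4}|I_t|=|I_t|/\ell .$$
Only finitely many $\sigma$ occur, hence only finitely many intervals
$I_t$. A minimal subfamily covering $\mathcal C$ has multiplicity at most
two. Thus $|\mathcal C|\ll1/\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cusp}]
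We may take $I=[-r,r]$. Fix $K\ge K_0$ and $\eta\in(0,1)$. We split the
domain of integration according to $k=k(t)$.

Suppose $k\le K$. Then $\lambda_4(t+iy)\ge2^{-K/2}c_0$, so
$|F|\ll_K\alpha_3^{1/2}$ at $t+iy$. By Proposition \ref{p:moment},
$|F|^{10/9}$ has integral $O_K(1)$ over these $t$. The part where $|F|>M$
therefore contributes $O_K(M^{-1/9})$.

Suppose $k>K$ and $y_k\le\eta$. By \eqref{e:peak} and Propositions
\ref{p:duality} and \ref{p:sparse}, the contribution is
$$\ll\sum_{k>K,\ y_k\le\eta}\big(\ell_k^{-1/10}+y_k^{1/10}\big)
\ll\ell_K^{-1/10}+\eta^{1/10}.$$

Finally suppose $k>K$ and $y_k>\eta$. By \eqref{e:birth}, the subspaces
$L_B$ lie in a finite subset of $\mathcal L$ which depends on $\eta$ but
not on $T$. Let $L$ be one of them. If $P_L$ has no root of multiplicity
four, then by \eqref{e:dL}
$$\int_Id_L(t+iy)^{-1/2}\,dt\ll_Ly^{1/2}.$$
If $P_L$ has such a root $z$, then $E_L=z$ and $L=\{(m,-zQm):m\in\R^4\}$.
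Since $L$ is rational, IR forces $z=0$. Then the integral over $|t|>My$ is
$\ll\int_{My}^\infty yt^{-2}dt=1/M$.

Let $T\to\infty$, then $M\to\infty$, and lastly $K\to\infty$ and
$\eta\to0$.
\end{proof}

\subsection{Cancellation}
We use the following combination of Ratner's orbit closure theorem
\cite{Ra} with \cite[Theorem 1.4]{Sh}, the latter being applied inside the
orbit closure.

\begin{thm}[Ratner, Shah]\label{t:shah}
Let $\tilde G$ be a connected finite cover of $G$, let $\Gamma$ be a
lattice in $\tilde G$, and let $\tilde H$ be the connected subgroup above
$H$. Lift $a_y$ and $u_t$ to one-parameter subgroups of $\tilde H$. For
each $x\in\tilde G/\Gamma$ there is an $\tilde H$-invariant probability
measure $\mu$ such that, for all bounded continuous $f$ and all
$\psi\in C_c(\R)$,
$$\int\psi(t)f(a_yu_tx)\,dt\longrightarrow\int\psi\,dt\int f\,d\mu
\quad\text{as }y\to0.$$
\end{thm}

\begin{proof}[Proof of Proposition \ref{p:twist}]
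We first recall why $F$ is automorphic. Let
$\vartheta(Z)=\sum_{x\in\Z^4}e^{\pi iZ[x]}$ on the Siegel upper half
space. Its square is a modular form of weight one and level four
\cite[Ch.~II, \S5]{Mu}. For $g\in G$ with $4\times4$ blocks $g_{ij}$, put
$$j(g)=\det(ig_{12}+g_{22}),\qquad
Z(g)=(ig_{12}+g_{22})^{-1}(ig_{11}+g_{21}).$$
These are the automorphy factor of ${}^tg$ at $i\,\mathrm{Id}$, and the
image of that point under ${}^tg$. So $\vartheta(Z(g))^2/j(g)$ is right
invariant under the principal congruence subgroup of level four.

Let $\tilde G$ be the connected double cover on which $j$ has a square
root, and let $\Theta=j^{-1/2}\vartheta(Z)$. This function is real
analytic, so the preimage of the congruence subgroup acts on it through a
character with values $\pm1$. Let $\Gamma$ be the kernel. We have
$Z(g_\tau)=\tau Q$ and $j(g_\tau)=y^{-2}(\det Q)^{-1/2}$. Hence
$\Theta(a_yu_tx)=(\det Q)^{1/4}F(\tau)$, where $x\in\tilde G/\Gamma$ is
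the class of a suitable lift of $g_Q$. It follows that
$F_M(\tau)=f(a_yu_tx)$ for a bounded continuous function $f$.

For $S>0$, let $f_S(x')=S^{-1}\int_0^Se^{-\pi is}f(u_sx')\,ds$. In the
integral to be estimated, replace $t$ by $t+sy$ and average over
$s\in[0,S]$. Since $a_yu_{sy}=u_sa_y$ and $\psi$ is uniformly continuous,
the integral equals
$$\int\psi(t)f_S(a_yu_tx)\,e^{-\pi it/y}\,dt+o(1).$$
By Theorem \ref{t:shah}, the upper limit of its absolute value is at most
$\|\psi\|_1\|f_S\|_{L^2(\mu)}$.

By the Howe--Moore theorem \cite{HM}, matrix coefficients of $\tilde H$ on
the orthogonal complement of the invariant vectors vanish at infinity. So
$c(s)=\langle f\circ u_s,f\rangle_\mu$ has a limit as $|s|\to\infty$.
Therefore
$$\|f_S\|_{L^2(\mu)}^2=\frac1{S^2}\int_0^S\!\!\int_0^S
c(s-s')\,e^{-\pi i(s-s')}\,ds\,ds'$$
tends to zero as $S\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:nonres}]
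Let $y=1/T$, and consider the positive measure
$$\mu_T(\varphi)=\frac1T\sum_{x\in\Z^4}e^{-\pi(Q[x]-T)/T}\varphi(Q[x]-T).$$
Let $\varphi(u)=\int\psi(t)e^{\pi itu}dt$ with $\psi\in C_c^\infty(\R)$.
Then $\int\varphi=2\psi(0)$, and
$$\mu_T(\varphi)=e^\pi\int\psi(t)F(t+iy)\,e^{-\pi it/y}\,dt .$$

On $|t|>My$, write $F=F_M+(F-F_M)$. The first term contributes $o(1)$, by
Proposition \ref{p:twist} and the bound $\int_{|t|\le My}|F_M|\le2M^2y$.
By Theorem \ref{t:cusp}, the contribution of the second term has an upper
limit which tends to zero as $M\to\infty$.

For $t=sy$ with $|s|\le M$, Poisson summation gives, uniformly,
$$yF(t+iy)\longrightarrow(\det Q)^{-1/2}(1-is)^{-2}.$$
Since $\int_\R(1-is)^{-2}e^{-\pi is}ds=2\pi^2e^{-\pi}$, letting
$M\to\infty$ shows that $\mu_T(\varphi)\to c_Q\int\varphi$.

The indicator function of $J$ lies between two such functions $\varphi$
whose integrals are arbitrarily close. To obtain them, multiply the
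Beurling--Selberg majorant and minorant by suitably normalized wide
dilates of a nonnegative Schwartz function with compactly supported
Fourier transform. Hence $\mu_T(J)\to c_Q|J|$. The exponential weight
tends to $1$ uniformly on $J$, and \eqref{e:asymp} follows.
\end{proof}

\section{The limiting density at resonant values}\label{s:res}

At a resonant $T$, the form $Q$ is very close to a multiple of an integral
form of small height. The distribution of its values is then governed by
the singular series of that form.

\subsection{Kloosterman's formula}
We need polynomial uniformity in both the form and the test function, so
we include the argument; compare \cite[\S\S20.3--20.4]{IK}. In this
subsection implied constants depend only on $\vre$.

Let $A$ be a positive definite integral symmetric $4\times4$ matrix. Put
$h=\|A\|$ and $D=\det A\le h^4$. For $m\ge1$, let $\nu_m$ be the
probability measure on $\{x\in\R^4:A[x]=m\}$ which is invariant under the
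orthogonal group of $A$. Define
$$\mathcal G_q(a,c)=\sum_{b\in(\Z/q)^4}e\Big(\frac{aA[b]+c\cdot b}q\Big),$$
$$\Sing(m)=\sum_{q\ge1}q^{-4}\sum_{a\in(\Z/q)^\times}
\mathcal G_q(a,0)\,e(-am/q).$$
Let $\kappa(q)$ be the order of the kernel of $2A$ on $(\Z/q)^4$. Squaring
the Gauss sum shows that, for $(a,q)=1$,
\begin{equation}\label{e:gauss}
|\mathcal G_q(a,c)|\le q^2\kappa(q)^{1/2},\qquad\kappa(q)\le16D .
\end{equation}
If also $(q,2D)=1$, completing the square gives
\begin{equation}\label{e:gauss2}
\mathcal G_q(a,c)=\Big(\frac Dq\Big)q^2\,
e\Big(-\frac{\overline{4a}\,\bar A[c]}q\Big),
\end{equation}
where bars denote inverses modulo $q$.

\begin{prop}\label{p:kloos}
The series $\Sing(m)$ converges absolutely. For every
$w\in C_c^\infty(\R^4)$,
\begin{multline*}
\sum_{x\in\Z^4,\ A[x]=m}w(x)=\frac{\pi^2m}{\sqrt D}\,\Sing(m)\int w\,d\nu_m\\
+O\Big(h^5m^{3/4+\vre}\int|\hat w(\xi)|(1+m|\xi|^2)\,d\xi\Big).
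\end{multline*}
\end{prop}

\begin{proof}
Let $K(q)$ be the largest absolute value of
$\sum_a\mathcal G_q(a,c)e(-am/q)$, where $c\in\Z^4$ is arbitrary and
$\bar a$ is restricted to an arbitrary interval modulo $q$. Write
$q=q_0q_1$, where $(q_0,2D)=1$ and all prime factors of $q_1$ divide $2D$.
Complete the sum, at the cost of a factor $\log 2q$, and factor it by the
Chinese remainder theorem. Modulo $q_1$ use \eqref{e:gauss}. Modulo $q_0$
use \eqref{e:gauss2} and Weil's bound
$$\sum_{a\in(\Z/q_0)^\times}e\Big(\frac{ua+v\bar a}{q_0}\Big)
\ll q_0^{1/2+\vre}(u,q_0)^{1/2}.$$
The result is $K(q)\ll h^2q^{3+\vre}q_0^{-1/2}(m,q_0)^{1/2}$. Since
$\sum_{q_1}q_1^{-1/2}\ll h$, we obtain
\begin{equation}\label{e:K}
\sum_{q\le X}q^{-3}K(q)\ll h^3m^\vre X^{1/2+\vre}.
\end{equation}
So $\Sing(m)$ converges absolutely, and its terms with $q>X$ contribute
$O(h^3m^\vre X^{-1/2+\vre})$.

By Fourier inversion it suffices to treat $w(x)=e(\xi\cdot x)$, with error
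$O(h^5m^{3/4+\vre}(1+m|\xi|^2))$. In this case the sum equals
$$\int_0^1\sum_{x\in\Z^4}e\big((\alpha+i/m)(A[x]-m)+\xi\cdot x\big)\,d\alpha.$$
Use the Farey dissection of order $P=\lfloor\sqrt m\rfloor$. Write
$\alpha=a/q+\beta$ and $z=\beta+i/m$. For fixed $q$ and $\beta$, the
residues $a$ which occur are those with $\bar a$ in a certain interval
modulo $q$. All reduced residues occur if $|\beta|<1/(2qP)$, and none if
$|\beta|>1/(qP)$. By Poisson summation the integrand is
$$e(-am/q-mz)\,q^{-4}\sum_{c\in\Z^4}\mathcal G_q(a,c)\,\Psi_z(\xi-c/q),$$
where
$$\Psi_z(\zeta)=\int_{\R^4}e(zA[x]+\zeta\cdot x)\,dx,\qquad
|\Psi_z(\zeta)|\le\frac1{|z|^2}
\exp\Big(-\frac{\pi|\zeta|^2}{2hm|z|^2}\Big).$$

On the arcs we have $\varrho=mq^2|z|^2\le5$. We claim that
\begin{equation}\label{e:Psi}
\sum_{c\ne0}|\Psi_z(\xi-c/q)|\ll h^2mq^2(1+m|\xi|^2).
\end{equation}
If $q|\xi|\le1/2$, then $|q\xi-c|\ge|c|/2$, and the sum is
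$\ll|z|^{-2}(h\varrho)^2\ll h^2mq^2$. If $q|\xi|>1/2$, the sum is
$\ll h^2m^2\ll h^2m^2q^2|\xi|^2$. This proves \eqref{e:Psi}.

For $c=0$ and $|\beta|\ge1/(2qP)$ we use only
$\int_{|\beta|\ge1/(2qP)}|\Psi_z(\xi)|\,d\beta\ll qP$. Thus we may drop
all terms with $c\ne0$, and extend the integral of the term $c=0$ to all
$\beta\in\R$. By \eqref{e:K} and \eqref{e:Psi}, the total error is
$$\ll h^2(1+m|\xi|^2)\,P\sum_{q\le P}q^{-3}K(q)
\ll h^5m^{3/4+\vre}(1+m|\xi|^2).$$

What remains is the part $q\le P$ of $\Sing(m)$, multiplied by
$$\int_\R\Psi_z(\xi)e(-mz)\,d\beta
=\frac{\pi^2m}{\sqrt D}\int e(\xi\cdot x)\,d\nu_m(x).$$
This identity is Fourier inversion in the variable $A[x]$. Completing the
series costs $O(h^3m^{3/4+\vre})$.
\end{proof}

As usual $\Sing(m)=\prod_p\Sing_p(m)$. Each factor is a limit of
normalized numbers of solutions modulo powers of $p$, and so is
nonnegative. For $p\nmid2D$ and $\chi=(\frac Dp)$, \eqref{e:gauss2} gives
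\begin{equation}\label{e:local}
\Sing_p(m)=\Big(1-\frac\chi{p^2}\Big)
\sum_{j\ge0,\ p^j\mid m}\Big(\frac\chi p\Big)^j .
\end{equation}

\subsection{Averaging the singular series}
Write $\Sing=\Sing^\flat\Sing^\sharp$, where $\Sing^\flat$ is the product
over the primes $p\le P_0=\exp(h^{1/4})$.

\begin{lemma}\label{l:average}
Suppose the entries of $A$ are coprime and $s\asymp1/h$. For
$\varphi\in C_c^\infty(\R)$ and large $T$,
$$s\sum_m\Sing^\flat(m)\varphi(sm-T)=\int\varphi+O(h^{-1/13}),$$
uniformly in $A$, $s$ and $T$.
\end{lemma}

\begin{proof}
The function $\Sing^\flat$ is the part of the series for $\Sing$ over
those $q$ with no prime factor above $P_0$. We denote sums over these $q$
by $\sum^\flat$. Apply Poisson summation in $m$ to each term. The
frequency $0$ occurs only for $q=1$ and gives $\int\varphi$. By
\eqref{e:gauss}, the other frequencies contribute at most
$$\sideset{}{^\flat}\sum_q\frac{\kappa(q)^{1/2}}{q^2}
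\sum_{a\in\Z,\ a\ne0}\Big|\hat\varphi\Big(\frac a{qs}\Big)\Big|
\ll s\sideset{}{^\flat}\sum_q\frac{\kappa(q)^{1/2}}q .$$
One elementary divisor of $A$ is $1$, and the others divide $D$. So
$\kappa(q)\le2(q,2D)^3$. Together with $\kappa(q)\le16D$, this gives
$\kappa(q)^{1/2}\ll(q,2D)D^{1/6}$. The error is therefore
$$\ll sD^{1/6}\sum_{n\mid2D}\ \sideset{}{^\flat}\sum_q\frac1q
\ll h^{-1/3+\vre}\log P_0=h^{-1/12+\vre}.$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:res}]
Let $T$ be large and resonant. Then $Q=s_0A+Q'$, where $s_0>0$, the matrix
$A$ is integral and symmetric with coprime entries, and
$$h=\|A\|\le T^{0.01},\qquad\|Q'\|\le T^{-0.99}.$$
It follows that $A$ is positive definite, $s_0\asymp1/h$, and
$D\sim s_0^{-4}\det Q$. Since $\Delta(h)\le T^{-0.99}$, IR implies that
$h\to\infty$ with $T$.

Fix a nonzero, nonnegative $\varphi\in C_c^\infty(\R)$. If $x\in\R^4$ and
$\varphi(Q[x]-T)\ne0$, then $|s_0A[x]-T|\ll T^{0.01}$. So only
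$O(T^{0.02})$ integer values $m=A[x]$ matter, and all of them satisfy
$m\sim T/s_0$. For each one, apply Proposition \ref{p:kloos} to
$$w(x)=\varphi(s_0m+Q'[x]-T)\,\omega(x/\sqrt T),$$
where $\omega\in C_c^\infty(\R^4)$ is fixed and equals $1$ on a large
ball. The derivatives of $w(\sqrt T\,\cdot)$ up to order seven are
$O(T^{0.07})$. Hence
$\int|\hat w(\xi)|(1+m|\xi|^2)\,d\xi\ll hT^{0.07}$. The errors add up to
$$\ll T^{0.09}h^6(hT)^{3/4+\vre}\ll T^{0.91}.$$

In the main terms write $x=\sqrt m\,u$ with $A[u]=1$. Then $Q[u]\sim s_0$
uniformly in $u$. Since all terms are nonnegative, we get
\begin{multline}\label{e:resonant}
\sum_{x\in\Z^4}\varphi(Q[x]-T)=O(T^{0.91})\\
+(1+o(1))\,c_QT\int Q[u]\sum_m\Sing(m)\,\varphi(mQ[u]-T)\,d\nu_1(u).
\end{multline}
If $\Sing$ is replaced by $\Sing^\flat$, the integral tends to
$\int\varphi$, by Lemma \ref{l:average}.

For large $h$ we have $P_0>2D$. So \eqref{e:local} gives
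$$|\log\Sing^\sharp(m)|\le\sum_{p\mid m,\ p>P_0}\frac1p+O(1/P_0).$$
As $\prod_{p\mid m}(1-1/p)^{-1}\ll\log\log m$, it follows that
$$(\log\log T)^{-1}\ll\Sing^\sharp(m)\ll\log\log T .$$
If DC holds, then $\Delta(h)\le T^{-0.99}$ gives
$\log T\ll\exp(h^{1/5})=o(P_0)$. Since $m$ has $O(\log T)$ prime factors,
in this case $\Sing^\sharp(m)\to1$ uniformly.

Insert these estimates into \eqref{e:resonant}, using $\Sing^\flat\ge0$.
Approximating the indicator function of $J$ from above and below by
functions $\varphi$ proves \eqref{e:bounds}, and \eqref{e:asymp} under DC.
\end{proof}

\section{Applications}

\begin{proof}[Proof of Corollary \ref{c:gaps}]
There are $x,x'\in\Z^d$ with $Q[x]/Q[x']$ irrational, since otherwise $Q$
would be proportional to an integral form. Restrict $Q$ to a sublattice of
rank four containing $x$ and $x'$. The restriction satisfies IR. By
\eqref{e:bounds}, for each $\vre>0$ it takes a value in $(T,T+\vre)$ for
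every large $T$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:shell}]
If $\|A\|\le h$ and $\|Q-sA\|$ is small, then $0<|A_{11}|\le h$ and
$$|Q_{ij}/Q_{11}-A_{ij}/A_{11}|\ll\|Q-sA\| .$$
So $\Delta(h)\gg h^{-C}$ for some $C$. Thus DC holds, and Theorem
\ref{t:main} applies.
\end{proof}

\section{Examples}\label{s:examples}

For $d\ge5$, the count $N(T,J)$ is asymptotic to the volume for every
irrational form \cite{Goe}. This fails for $d=4$.

\begin{prop}
Let $J$ be a nonempty bounded open interval. The irrational positive
definite forms in four variables with
$\limsup_{T\to\infty}N(T,J)/T=\infty$ contain a dense $G_\delta$ set.
\end{prop}

\begin{proof}
Fix an integral form $A$, and let $r(m)$ be the number of solutions of
$A[x]=m$. By Proposition \ref{p:kloos},
$$r(m)=\pi^2D^{-1/2}m\,\Sing(m)+O_A(m^{4/5}).$$
Since $\sum_{m\le X}r(m)\gg_AX^2$, some $m_0$ has $\Sing(m_0)>0$. Let $n$
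be a product of distinct primes $p\nmid2Dm_0$ with $(\frac Dp)=1$.
Multiplying $m_0$ by $n^2$ does not change the local factors at primes not
dividing $n$. So \eqref{e:local} gives
$$\Sing(m_0n^2)\ge\Sing(m_0)\prod_{p\mid n}(1+1/p).$$
By Dirichlet's theorem this is unbounded as $n$ varies. Hence $r(m)/m$ is
unbounded.

Let $U_j$ be the set of forms such that $N(T,J)>jT$ for some $T>j$. This
set is open. By the above it contains every positive multiple of a
positive definite integral form, so it is dense. Intersect all the $U_j$
and remove the countably many rays through integral forms. Baire's theorem
completes the proof.
\end{proof}

\end{document}
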